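\documentclass[letterpaper,11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{fullpage}
\usepackage[colorlinks=true,linkcolor=blue]{hyperref}

\newcommand{\bA}{\mathbb{A}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\bH}{\mathbb{H}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\rd}{\,\mathrm{d}}
\newcommand{\bs}{\backslash}
\newcommand{\abs}[1]{\lvert#1\rvert}
\newcommand{\half}{\tfrac12}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\GSp}{GSp}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Nrd}{Nrd}
\DeclareMathOperator{\Speh}{Speh}
\DeclareMathOperator{\St}{St}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Ht}{ht}
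\DeclareMathOperator{\re}{Re}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{coro}[theorem]{Corollary}
\newtheorem{conj}[theorem]{Conjecture}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title{Twisted linear periods of cusp forms over global fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $E/F$ be a separable quadratic extension of global fields and $\chi$ a
Hecke character of $E$. We determine, in terms of its Jacquet--Langlands
transfer, when a cuspidal representation of an inner form of $\GL_{2n}$ has a
nonzero period against $\chi$ over the centralizer of $E$. The characteristic
and the ramification are arbitrary, and the transfer may be residual. For a
cuspidal transfer this proves the direct part of a conjecture of Xue and
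Zhang. For a residual transfer three families occur, and in two of them no
central value intervenes. We also obtain an exact formula for the period, and
we settle the converse part of the conjecture.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Linear periods}
Let $E/F$ be a separable quadratic extension of global fields of any
characteristic, and write $\bA$ for the ad\`eles of $F$. Consider a central
simple $F$-algebra $\cA$ of degree $2n$ which contains $E$, and the
centralizer $\cB$ of $E$. Put $G=\cA^\times$ and $H=\cB^\times$, and write
$Z$ for the center of $G$. At a place $v$ we have $\cA_v=M_{r_v}(D_v)$ with
$D_v$ a division algebra of degree $d_v$. Fix a unitary character $\chi$ of
$\bA_E^\times/E^\times$ and put $\mu=\chi|_{\bA^\times}$. For an irreducible
cuspidal automorphic representation $\pi$ of $G(\bA)$ with central character
$\mu^{-n}$, the twisted linear period is
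\[
P_\chi(\varphi)=\int_{Z(\bA)H(F)\bs H(\bA)}\varphi(h)\chi(h)\rd h,
\quad \varphi\in\pi.
\]

Let $\pi_0$ be the Jacquet--Langlands transfer of $\pi$, that is, the
discrete automorphic representation of $\GL_{2n}(\bA)$ whose local components
transfer to those of $\pi$. It exists if $F$ is a number field~\cite{Bad,BR},
and also if $\cA$ is split or is a division algebra~\cite{BRo}. For the other
algebras over function fields we know of no published proof, and there its
existence is an assumption. By the classification of the discrete spectrum,
\[
\pi_0=\Speh(\sigma,k)
\]
for a unitary cuspidal representation $\sigma$ of $\GL_{2n/k}(\bA)$. Although
$\pi$ is cuspidal, $k$ can be larger than one when $\cA$ is not split.

Let $V$ be a Langlands parameter at $v$, and put
$V^*=V^\vee\otimes\mu_v^{-1}$. We call $V$ \emph{self-dual} if $V\simeq V^*$.
In that case
\[
\epsilon(V)=\epsilon(\half,V_E\otimes\chi_v,\psi_E)
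\]
is a sign. Here $V_E$ is the restriction to $E_v$, and $\psi_E$ is any
nontrivial character of $E_v/F_v$. An irreducible $V$ is called
\emph{symplectic} (resp.\ \emph{orthogonal}) if $\wedge^2V\otimes\mu_v$
(resp.\ $\Sym^2V\otimes\mu_v$) has a nonzero invariant vector.

For number fields, Xue and Zhang made the following
conjecture~\cite[Conjecture~1.1]{XZ}.

\begin{conj}\label{conj:XZ}
\textup{(i)} If $P_\chi\neq0$ on $\pi$, then
$L(\frac12,\pi_{0,E}\otimes\chi)\neq0$ and $L(s,\pi_0,\wedge^2\otimes\mu)$
has a simple pole at $s=1$. The parameter $\phi_v$ of each $\pi_v$ lands in
$\GSp_{2n}(\C)$ with similitude $\mu_v^{-1}$, and
$\epsilon(\phi_v)=(-1)^{r_v}$.

\textup{(ii)} Suppose that $n$ is odd or that $E/F$ splits at infinity. Then
every cuspidal $\pi_0$ satisfying the two conditions on $L$-functions is the
transfer of some $\pi$, on some $\cA\supset E$, with $P_\chi\neq0$. For odd
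$n$ one can take $\cA$ of index at most two.
\end{conj}

We have normalized the local sign so that it is the one predicted by Prasad
and Takloo-Bighash~\cite{PTB}. Their root number
$\epsilon(\frac12,\phi_v\otimes\Ind\chi_v)$ equals
$\epsilon(\phi_v)\eta_v(-1)^n\chi_v(-1)^n$, where $\eta$ is the quadratic
character of $E/F$.

The case $n=1$ goes back to Waldspurger~\cite{Wal}, and the case $\chi=1$ is
the Guo--Jacquet conjecture~\cite{Guo}, for which see also~\cite{FMW,PWZ}.
Xue and Zhang prove part (i) when $\cA$ has index at most two, $E/F$ splits
at infinity, $\pi_{0,E}$ is cuspidal and some $\pi_v$ is elliptic. Local
consequences are drawn in~\cite{XY}. Matringe, Offen and Yang~\cite{MOY} give
a necessary and sufficient condition for $P_\chi\neq0$ when $F$ is a number
field, $\chi=1$ and $k=1$. Our main theorem has none of these restrictions.
Let $S_l$ be the irreducible representation of $\mathrm{SL}_2(\C)$ of
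dimension $l$.

\begin{theorem}\label{thm:main}
Let $F$ be a global field, and let $\pi$ be cuspidal with transfer
$\Speh(\sigma,k)$. Then $P_\chi\neq0$ on $\pi$ if and only if the following
three conditions hold.
\begin{enumerate}
\item One of the following occurs:
 \begin{enumerate}
 \item $k$ is odd, $L(s,\sigma,\wedge^2\otimes\mu)$ has a pole at $s=1$, and
 $L(\frac12,\sigma_E\otimes\chi)\neq0$;
 \item $k$ is even and $L(s,\sigma,\wedge^2\otimes\mu)$ has a pole at $s=1$;
 \item $k$ is even and $L(s,\sigma_E\otimes\chi)$ has a pole at $s=1$.
 \end{enumerate}
\item For every place $v$ and every symplectic irreducible summand $V$ of the
parameter of $\sigma_v$,
\[
\epsilon(V)^k=(-1)^{k\dim V/d_v}.
\]
\item If $v$ splits in $E$, $\chi_v=(\chi_1,\chi_2)$, and $k/d_v$ is an odd
integer, then the parameter of $\sigma_v$ has no summand
$\chi_i^{-1}\otimes S_l$ with $l<d_v$ and $d_v-l$ odd.
\end{enumerate}
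\end{theorem}

The exponent in (2) is an integer because $\pi_0$ transfers to $G$. Condition
(3) is empty if $k=1$, and at a real place it concerns only $l=1$. Behind the
theorem is an exact formula, Theorem~\ref{thm:formula}.

\begin{coro}\label{cor:direct}
If $\pi_0$ is cuspidal, then part \textup{(i)} of Conjecture~\ref{conj:XZ}
holds, over every global field.
\end{coro}

\begin{remark}
In case (c), either $\sigma$ is a character with $\sigma_E\chi=1$, or
$\sigma$ is the dihedral representation of $\GL_2(\bA)$ induced from
$\chi^{-1}$. The second possibility is invisible when $\chi=1$. Over a number
field, every pair $(\sigma,k)$ as in (b) or (c) occurs. Indeed, let $\cA$ have
invariants $\pm1/k$ at two inert places where $\sigma$ is unramified, and be
split elsewhere. Then $\Speh(\sigma,k)$ comes from a cuspidal
$\pi$~\cite[Section~18]{BR}, and (2) and (3) hold. In case (b) the pole of
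$L(s,\pi_0,\wedge^2\otimes\mu)$ at $s=1$ has order $k$. So part (i) of the
conjecture does not extend verbatim to $k>1$, and Theorem~\ref{thm:main} is
its replacement.
\end{remark}

We turn to the converse. For a cuspidal $\pi_0$, let $I_v$ be the set of
integers $a\geq0$ such that $2^a$ divides $\dim V$ for all irreducible
summands $V$ of the parameter of $\pi_{0,v}$, and
$\epsilon(V)=(-1)^{\dim V/2^a}$ for the symplectic ones. We have $I_v=\{0\}$
for almost all $v$.

\begin{theorem}\label{thm:converse}
Let $F$ be a number field. Let $\pi_0$ be cuspidal with central character
$\mu^{-n}$, such that $L(s,\pi_0,\wedge^2\otimes\mu)$ has a pole at $s=1$ and
$L(\frac12,\pi_{0,E}\otimes\chi)\neq0$. Then $\pi_0$ is the transfer of some
$\pi$ with $P_\chi\neq0$ if and only if there is a family
$(a_v)\in\prod_vI_v$ whose maximum is zero or is attained at an even number
of places.

For every $E/F$ and every $n\geq2$ there is such a $\pi_0$, with $\chi=1$,
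for which no such family exists. If $n$ is even, this happens even with all
$I_v$ nonempty.
\end{theorem}

Thus part (ii) of the conjecture needs a correction. For even $n$ there is a
global obstruction in addition to the local ones. Sufficient conditions for
the converse were given in~\cite{XZ} and, for $\chi=1$, in~\cite{MOY}.

\subsection{The doubled period}
Our starting point is the method of~\cite{MOY}, which builds on~\cite{JLR}.
One integrates a truncated Eisenstein series on $\GL_2(\cA)$ over
$(\cA\otimes E)^\times$. The closed orbit on the flag variety yields
$P_\chi\otimes P_\chi$, and the open orbit yields an Euler product $J(s)$,
the intertwining period. The period $P_\chi$ is nonzero exactly when $J(s)$
has a pole at $s=0$. The study of the local factors of $J(s)$ through
multiplicativity and a functional equation obtained by globalization also
comes from earlier work~\cite{Mat,SX,MOY}.

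We add three things. First, we compute the order of the local period at $s=0$
for \emph{every} irreducible unitary representation, generic or not
(Theorem~\ref{thm:order}). The point is to use the functional equation to
make all the exponents of the Langlands data nonnegative, after which only
the tempered part matters. Second, for a discrete series we deduce the order
from its parity. The unknown constant in the functional equation turns out to
be independent of $(E,\chi)$, so it can be tested on $E=F\times F$. This
uses no case of the conjecture of Prasad and Takloo-Bighash and no uniqueness
of linear periods, which is why it works in every characteristic. Third, we
compare the parameters of $\pi_v$ and $\pi_{0,v}$, which can differ when
$k>1$. This comparison is the source of conditions (2) and (3).

\subsection{Notation and Convention}\label{ss:notation}
Characters are viewed as characters of general linear groups through the
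reduced norm, and $\nu=\abs{\Nrd}$. The symbol $\times$ denotes normalized
induction from a block upper triangular parabolic subgroup. The central
character of $\pi$ is $\omega_\pi$, and $\pi^*=\pi^\vee\otimes\mu^{-1}$. We
call $\pi$ self-dual if $\pi\simeq\pi^*$. We write $\doteq$ for equality up
to a positive constant independent of the sections and the complex variables.
We write $\ord$ for the order of the \emph{pole} at $s=0$ of a function or a
family of linear forms; it is negative at a zero. Put
$C_m=\{\frac{1-m}2,\frac{3-m}2,\dots,\frac{m-1}2\}$.

Discrete series are unitary. Archimedean representations are smooth of
moderate growth. The Langlands quotient $\pi$ of
$\delta_1\nu^{e_1}\times\dots\times\delta_t\nu^{e_t}$ has parameter
$\phi_\pi=\bigoplus\phi_{\delta_i}\nu^{e_i}$, and $e_i$ is called the
exponent of the $i$-th factor. Global $L$-functions are complete, and their
local factors are those of the parameters. We use the following known facts.

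(F1) Over a local field, a product of irreducible unitary representations of
groups $\GL_r(D)$ is irreducible~\cite{Sec,BHLS,BR}.

(F2) For a local parameter $\phi$ of dimension $N$ we have
$\epsilon(\frac12,\phi\otimes\phi^\vee,\psi)=\det\phi(-1)^{N-1}$. This
is~\cite{BH}, or a direct computation in the archimedean case.

(F3) We have $\epsilon(V)=1$ if $v$ splits in $E$, if $V=V_1\oplus V_1^*$, or
if $V$ is orthogonal~\cite[Section~5]{GGP}. The last case rests on Deligne's
theorem~\cite{Del}, which holds in every characteristic.

(F4) Let $\sigma$ be unitary cuspidal. The functions
$L(s,\sigma\times\sigma^\vee)$, $L(s,\sigma_E\otimes\chi)$,
$L(s,\sigma,\wedge^2\otimes\mu)$ and $L(s,\sigma,\Sym^2\otimes\mu)$ are
meromorphic and satisfy the usual functional equations. They are finite and
nonzero for $\re s>1$, and at $s=1$ they have no zero and at most a simple
pole~\cite{Sha90,Sha97,She,Laf}. The first has a pole at $s=1$. The product
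of the last two has a simple pole there if $\sigma\simeq\sigma^*$, and no
pole otherwise. The second is finite at $\frac12$. It has a pole at $1$
exactly when $\sigma^\vee$ is an isobaric summand of the automorphic
induction of $\chi$, and then the symmetric square has a pole too.

\section{The doubled period}

\subsection{The global identity}
In this section $\cA=M_r(D)$ is any central simple algebra, of degree $N=rd$.
It need not contain $E$. Write $E=F\tau\oplus F$ and
$q(X)=(X+\tau)(X+\bar\tau)=X^2+q_1X+q_0$. Put $G'=\GL_2(\cA)$ and
$H'=(\cA\otimes E)^\times$. Right multiplication on the space of row vectors
$D^r\otimes E=D^r\tau\oplus D^r$ embeds $H'$ in $G'$:
\[
a\tau+b\mapsto\begin{pmatrix}b+q_1a&-q_0a\\a&b\end{pmatrix}.
\]
Let $P\subset G'$ be the upper triangular parabolic subgroup with Levi
subgroup $G\times G$. Then $P\cap H'$ is the diagonal copy of $G$, on which
$\chi$ restricts to $\mu$. Extend $\Ht(g_1,g_2)=\nu(g_1)/\nu(g_2)$ to
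$G'(\bA)$ by the Iwasawa decomposition.

Let $\pi_1,\pi_2$ be unitary cuspidal representations of $G(\bA)$ with
$\omega_{\pi_1}\omega_{\pi_2}\mu^N=1$. For a $K$-finite
$f\in\pi_1\times\pi_2$, viewed as a function on $G'(\bA)$, put
$f_s=\Ht^sf$. Let $\cE(f,s)$ be the Eisenstein series and
$M(s):\pi_1\times\pi_2\to\pi_2\times\pi_1$ the intertwining operator. Define
\[
J(f,s)=\int_{G(\bA)\bs H'(\bA)}\int_{Z(\bA)G(F)\bs G(\bA)}
f_s(gh)\chi(gh)\rd g\rd h.
\]
If $E\subset\cA$, choose $\xi\in G'(F)$ which conjugates the center
$E^\times$ of $H'$ to the diagonal $E^\times$, so that
$\xi H'\xi^{-1}=\GL_2(\cB)$. Put $P_\cB=P\cap\GL_2(\cB)$. If moreover
$\omega_{\pi_1}\mu^{N/2}=1$, define
\[
\cZ(f)=\int_{P_\cB(\bA)\bs\GL_2(\cB)(\bA)}
(P_\chi\otimes P_\chi)(f[h\xi])\chi(h)\rd h,
\]
where $f[g]\in\pi_1\otimes\pi_2$ is the value of the section $f$ at $g$. In
all other cases put $\cZ=0$. Sections of small support show that $\cZ\neq0$
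if and only if $P_\chi$ is nonzero on both $\pi_1$ and $\pi_2$.

We give unipotent adelic quotients volume one, and we give
$\{x\in F^\times\bs\bA^\times\mid1<\abs x\leq\abs z\}$ the volume
$\log\abs z$. The other Haar measures are arbitrary, and quotients carry
quotient measures.

\begin{prop}\label{prop:MS}
The integral $J(f,s)$ converges for $\re s\gg0$, continues meromorphically,
and satisfies $J(M(s)f,-s)=J(f,s)$. It has at most a simple pole at $s=0$,
and
\[
N\Res_{s=0}J(f,s)=\cZ(M(0)f)-\cZ(f).
\]
\end{prop}

\begin{proof}
We use the theory of Eisenstein series over global fields~\cite[I.2, II.1,
IV]{MW}. For large $T$, the truncation $\Lambda^T\cE(f,s)$ is a meromorphic
family of rapidly decreasing functions. Both it and $M(s)$ are holomorphic at
$s=0$. For $\re s\gg0$,
\[
\Lambda^T\cE(f,s)(g)=\sum_{\gamma\in P(F)\bs G'(F)}
\bigl(f_s\mathbf 1_{\Ht\leq T}-(M(s)f)_{-s}\mathbf 1_{\Ht>T}\bigr)(\gamma g).
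\]
Let $\|\cdot\|$ be a height on $Z(\bA)G'(F)\bs G'(\bA)$. Since cusp forms
decrease rapidly, for any $y$ both terms in the parentheses are
$O(\Ht^{2N}\|\cdot\|^{-y})$ once $\re s$ is large. The series
$\sum_\gamma\Ht(\gamma g)^{2N}$ converges and has moderate growth. So the sum
of the absolute values is bounded. As $Z(\bA)H'(F)\bs H'(\bA)$ has finite
volume, the integral $I_T(f,s)$ of $\Lambda^T\cE(f,s)\chi$ over this space
may be unfolded along the orbits of $H'(F)$ on $P(F)\bs G'(F)$.

These orbits are listed in Lemma~\ref{lem:orbits}. Those which are neither
open nor closed contribute zero, by cuspidality. The function $\Ht$ is
bounded on $H'(\bA)$. Indeed $\Ht(g)$ is $\nu(g)$ divided by the square of a
Pl\"ucker norm of the lower row $(a,b)$ of $g$, and for $g\in H'$ the reduced
norm of $g$ is a polynomial in $(a,b)$ with the same homogeneity under $G$.
Hence for large $T$ the open orbit contributes $J(f,s)$.

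There is a closed orbit only if $E$ embeds in $\cA$. Let $A_T(f,s)$ be its
contribution to the integral of the first term. Take $z\in\bA^\times$ with
$\abs z>1$ and put $\alpha=(\omega_{\pi_1}\mu^{N/2})(z)\abs z^{Ns}$.
Translation by $\mathrm{diag}(z,1)$ shows that $(1-\alpha^{-1})A_T(f,s)$ is
the same integral taken over $T\abs z^{-N}<\Ht\leq T$. The latter is entire.
If $\omega_{\pi_1}\mu^{N/2}=1$, its value at $s=0$ is $\cZ(f)\log\abs z$;
otherwise we may choose $z$ with $\alpha\neq1$ at $s=0$. So $A_T(f,s)$ is
meromorphic, with at most a simple pole at $0$, of residue $\cZ(f)/N$. The
same translation shows that the integral over $\Ht>T$ continues to
$-A_T(f,s)$. Therefore
\[
I_T(f,s)=J(f,s)+A_T(f,s)+A_T(M(s)f,-s).
\]
The proposition follows, because $I_T$ is holomorphic at $0$,
$\cE(M(s)f,-s)=\cE(f,s)$ and $M(-s)M(s)=1$.
\end{proof}

\subsection{Local periods}
Let $F$ be a local field, $E$ a quadratic \'etale algebra and $\chi$ a
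unitary character of $E^\times$. Define $G,G',H'$ as above. For a
representation $\pi$ of $G$ of finite length, let
$\langle\cdot\rangle:\pi\otimes\pi^*\to\mu^{-1}$ be the canonical pairing.
Put
\[
J(\pi)(f)=\int_{G\bs H'}\langle f(h)\rangle\chi(h)\rd h,
\quad f\in\pi\times\pi^*.
\]
Thus $J(\pi\nu^s)$ is a family of linear forms on
$\pi\nu^s\times\pi^*\nu^{-s}$. It has no zeros, as one sees from sections
supported in the open orbit $PH'$. For a parameter $\phi$ put
\[
\cL(s,\phi)=\frac{L(s+\frac12,\phi_E\otimes\chi)\,
L(2s,\wedge^2\phi\otimes\mu)}{L(2s+1,\Sym^2\phi\otimes\mu)}.
\]
Let $\beta(\phi)$ be the number, with multiplicity, of the symplectic
irreducible summands $V$ of $\phi$ such that
$\epsilon(V)\neq(-1)^{\dim V/d}$. The next two statements are proved in
Sections~\ref{sec:orbits} and~\ref{sec:order}.

\begin{prop}\label{prop:basic}
For irreducible $\pi$, the integral $J(\pi\nu^s)$ converges for $\re s\gg0$
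and continues meromorphically. If all data are unramified and normalized, its
value on the spherical section is $\cL(s,\phi_\pi)$.
\end{prop}

\begin{theorem}\label{thm:order}
For every irreducible unitary representation $\pi$ of $\GL_r(D)$,
\[
\ord J(\pi\nu^s)=\ord\cL(s,\phi_\pi)-\beta(\phi_\pi).
\]
\end{theorem}

Return to the global setting, and consider the pairing
\begin{equation}\label{eq:pairing}
(\varphi_1,\varphi_2)\mapsto
\int_{Z(\bA)G(F)\bs G(\bA)}\varphi_1(g)\varphi_2(g)\mu(g)\rd g
\end{equation}
on $\pi_1\otimes\pi_2$. If it vanishes then $J(f,s)=0$. Otherwise it
identifies $\pi_2$ with $\pi_1^*$, and for a pure tensor $f$ and $\re s\gg0$
we have
\begin{equation}\label{eq:euler}
J(f,s)=\prod_vJ(\pi_{1,v}\nu^s)(f_{v,s}).
\end{equation}

\section{Speh parameters}

\subsection{Intertwining operators}
Let $F$ be local. Standard intertwining operators
$M(a,b):a\times b\to b\times a$ are defined with permutation matrices. If
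$a,b$ are twists of discrete series and $V=\phi_a\otimes\phi_b^\vee$, the
formula for the Plancherel measure reads
\begin{equation}\label{eq:plancherel}
M(b,a)M(a,b)\doteq\frac{\gamma(1,V,\psi)}{\gamma(0,V,\psi)}
\doteq\frac{L(0,V)L(0,V^\vee)}{L(1,V)L(1,V^\vee)}.
\end{equation}
See~\cite{Art} for the archimedean case. In the nonarchimedean case both
sides are multiplicative, and for cuspidal data they are determined by the
point of reducibility~\cite{Sil,BHLS}.

Put $R(a,b)=L(1,V)L(0,V)^{-1}M(a,b)$. More generally, $R$ denotes the
operator, normalized in this way, from a product of twists of discrete series
to any rearrangement of it. By~\eqref{eq:plancherel}, a composite of
operators $R$ is $\doteq R$, as a meromorphic function of the twists. If the
exponents of the source are nonincreasing, then $R$ is holomorphic and
nonzero. If $R$ only exchanges factors with equal exponents, then it is
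holomorphic and invertible.

\begin{lemma}\label{lem:surj}
Let $\pi_1,\pi_2$ be irreducible unitary, with standard modules
$\Pi_1,\Pi_2$. Let $\cS_s$ be a rearrangement of
$\Pi_1\nu^s\times\Pi_2\nu^{-s}$ whose exponents are nonincreasing at $s=0$.
Then the map
\[
p_s:\cS_s\xrightarrow{R}\Pi_1\nu^s\times\Pi_2\nu^{-s}
\to\pi_1\nu^s\times\pi_2\nu^{-s}
\]
is holomorphic at $s=0$, and $p_0$ is surjective.
\end{lemma}

\begin{proof}
Holomorphy is clear. The representation $\pi_i$ is the image of $\Pi_i$ in
the reversed product. So $p_0$, followed by an embedding, is an operator $R$
with source $\cS_0$, and is nonzero. Its target is irreducible by (F1).
\end{proof}

Put $\lambda(s,\phi)=L(2s,\phi\otimes\phi^\vee)/L(2s+1,\phi\otimes\phi^\vee)$
and $w(x)=\left(\begin{smallmatrix}0&1\\1&x\end{smallmatrix}\right)\in G'$.

\begin{lemma}\label{lem:localM}
Let $\pi$ be irreducible unitary. Then
$\lambda(s,\phi_\pi)^{-1}M(\pi\nu^s,\pi\nu^{-s})$ is holomorphic at $s=0$,
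and its value there is a positive multiple of the scalar $\omega_\pi(-1)$.
\end{lemma}

\begin{proof}
Let $\pi$ be a discrete series. The value is a nonzero scalar by (F1). Take
the section $f$ supported in the big cell with $f(w(x))=\Phi(x)e\otimes e$,
where $0\neq e\in\pi$ and $\Phi\geq0$ is a test function with $\Phi(1)>0$.
For $s>0$ the Bruhat decomposition gives
\[
\bigl((Mf)(w(0)),e\otimes e\bigr)\doteq\omega_\pi(-1)\int_G
\abs{(\pi(y)e,e)}^2\Phi(y)\nu(y)^{2s}\rd^\times y.
\]
Since $\lambda(s,\phi_\pi)>0$, the scalar has the stated sign.

In general let $a_1\times\dots\times a_t$ be the standard module. Apply
Lemma~\ref{lem:surj} with
$\cS_s=a_1\nu^s\times a_1\nu^{-s}\times\dots\times a_t\nu^s\times
a_t\nu^{-s}$. We have
$\lambda^{-1}M\circ p_s\doteq p_{-s}\circ\prod_iR(a_i\nu^s,a_i\nu^{-s})$, and
the lemma follows from the first case.
\end{proof}

\subsection{Transfer of Speh representations}\label{ss:speh}
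Let $\pi$ be cuspidal with transfer $\pi_0=\Speh(\sigma,k)$. Fix a place $v$
and drop it from the notation. The parameter of $\sigma$ is a sum of terms
$V\nu^\alpha$, with $V$ irreducible and bounded and $\abs\alpha<\frac12$. The
terms with $\alpha\neq0$ come in pairs $V\nu^{\pm\alpha}$. The parameters of
$\pi_0$ and $\pi$ are
\[
\phi_0=\bigoplus V[k]\nu^\alpha,\qquad\phi=\bigoplus V[k]'\nu^\alpha,
\qquad\text{where } V[k]=\bigoplus_{e\in C_k}V\nu^e,
\]
and $V[k]'$ is given as follows; see~\cite[Section~3]{Bad}, \cite{BHLS}
and~\cite[Theorem~13.8]{BR}. If $d\mid\dim V$, then $V[k]'=V[k]$. Otherwise
write $V=\rho\otimes S_l$ with $\rho$ an irreducible representation of the
Weil group, and put $h=d/\gcd(d,\dim\rho)$. Then $h\mid k$ and $l=ah+b$ with
$0<b<h$, and
\begin{equation}\label{eq:LJ}
V[k]'=\bigoplus_{e\in C_b+hC_{k/h}}\rho\otimes S_{(a+1)h}\nu^e\ \oplus
\bigoplus_{e\in C_{h-b}+hC_{k/h}}\rho\otimes S_{ah}\nu^e.
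\end{equation}
Here $S_0=0$. Over $\R$ this case occurs when $d=h=2$ and $V=\rho$ is a
character; then $l=1$, and $S_2$ stands for
$\Ind_{W_\C}^{W_\R}(z/\sqrt{z\bar z})$.

The $\gamma$-factors of twists, tensor squares, exterior squares and
symmetric squares do not change when the parameter of a discrete series is
replaced by that of its cuspidal support. For $\GL_2(\R)$ this means the two
characters of a principal series containing it. In particular these
$\gamma$-factors are the same for $\phi$ and $\phi_0$.

For an irreducible parameter $X$ put
\[
o_1(X)=\ord L(s,X\otimes\overline X),\quad
o_2(X)=\ord L(s+\half,X_E\otimes\chi),\quad
o_3(X)=\ord\frac{L(s,\wedge^2X\otimes\mu)}{L(s,\Sym^2X\otimes\mu)},
\]
and extend the $o_i$ additively. The formulas for $o_2$ and $o_3$ remain
valid for reducible $X$. Put
$\partial_i=o_i(V[k]'\nu^\alpha)-o_i(V[k]\nu^\alpha)$. These numbers vanish
if $d\mid\dim V$. They also vanish if $\alpha\neq0$, since then no pole
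occurs.

Assume that $d\nmid\dim V$ and $\alpha=0$. Let $\kappa(V)$ be $1$, $-1$ or
$0$ according as $V$ is symplectic, orthogonal or neither. Let $t$ be the
multiplicity of $\rho^\vee$ in $\Ind\chi$, which means $\chi_1\oplus\chi_2$
if $E$ splits. The integer $r_0=h\dim\rho/d$ is prime to $h$, and
$k\dim V/d=(k/h)lr_0$. Define $\iota,\iota'\in\{0,1\}$ by
\begin{align*}
\iota=1&\iff k\text{ is even and }k\dim V/d\text{ is odd}
\iff h\text{ is even and }k/h,\ l\text{ are odd},\\
\iota'=1&\iff a=0\text{ and }k/h,\ h-l\text{ are odd}.
\end{align*}
We call a term of~\eqref{eq:LJ} \emph{centered} if $e=0$. There is none if
$k/h$ is even. If $k/h$ is odd, the centered terms are
$\rho\otimes S_{(a+1)h}$ when $b$ is odd, and $\rho\otimes S_{ah}$ when $h-b$
is odd.

\begin{lemma}\label{lem:compare}
We have $\partial_1\equiv\iota\pmod2$, $\partial_2=-t\iota'$ and
$\partial_3=-\kappa(V)\iota$.
\end{lemma}

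\begin{proof}
Let $F$ be nonarchimedean. To $X=\rho\otimes S_j\nu^e$ attach
$y=e+\frac{j-1}2$, and keep the terms with $j=0$ in~\eqref{eq:LJ}. Then
$V[k]$ and $V[k]'$ both have $k$ terms, and for both $y$ runs through
$\frac{l-1}2+C_k$. The identity
$L(s,\rho\otimes S_j)=L(s+\frac{j-1}2,\rho)$ and the Clebsch--Gordan formula
give the following. We have $o_1(X)=1$ if $e\leq0\leq y$, and $o_1(X)=0$
otherwise. We have $o_2(X)=t$ if $y=-\frac12$ and $j>0$, and $o_2(X)=0$
otherwise. Finally
\[
o_3(X)=(-1)^{2y}\kappa(\rho)o_1(X)=(-1)^{k-1}\kappa(V)o_1(X).
\]
Since $y<0$ implies $e\leq0$, the sum of the $o_1(X)$ is
$\#\{e\leq0\}-\#\{y<0\}$. The exponents $e$ are symmetric about $0$. So
$2\partial_1$ is the increase in the number of centered terms from $V[k]$ to
$V[k]'$, which is $2\iota$ by the list above. This gives $\partial_1$ and
$\partial_3$. A term with $j=0$ has $y=-\frac12$ exactly when it is centered,
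and this gives $\partial_2$.

Let $F=\R$. For each integer $e\in2C_{k/2}$ we compare
$X'=\rho\otimes S_2\nu^e$ with $X=\rho\nu^{e+1/2}\oplus\rho\nu^{e-1/2}$. We
have $o_1(X)=0$, while $o_1(X')=\ord\Gamma(s+2e)\Gamma(s+2e+1)$ is odd only
for $e=0$. Also $\wedge^2X'=\wedge^2X$. Up to units at $s=0$, the duplication
formula gives
\[
\frac{L(s+\frac12,X'_E\otimes\chi)}{L(s+\frac12,X_E\otimes\chi)}=(s+e)^t,
\qquad
\frac{L(s,\Sym^2X'\otimes\mu)}{L(s,\Sym^2X\otimes\mu)}=(s+2e)^{-\kappa(V)}.
\]
The value $e=0$ occurs exactly when $k/2$ is odd, that is, when
$\iota=\iota'=1$.
\end{proof}

\subsection{The global intertwining operator}
For number fields and $k=1$ the next result is in~\cite{MOY}. Related local
signs for inner forms are studied in~\cite{AKMS}.

\begin{prop}\label{prop:M0}
Let $\cA$ have even degree $N$, and let $\pi$ be cuspidal with transfer
$\Speh(\sigma,k)$. Then $M(0)=-1$ on $\pi\times\pi$.
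\end{prop}

\begin{proof}
We have $M(0)^2=1$ and $\prod_v\omega_{\pi_v}(-1)=1$. So by
Lemma~\ref{lem:localM}, $M(0)$ is the sign at $s=0$ of
\[
\prod_v\lambda(s,\phi_v)=
\prod_{j=0}^{k-1}\frac{L(2s-j,\sigma\times\sigma^\vee)}
{L(2s+j+1,\sigma\times\sigma^\vee)}\cdot
\prod_v\frac{Q_v(2s)}{Q_v(2s+1)},\qquad
Q_v(x)=\frac{L(x,\phi_v\otimes\phi_v^\vee)}
{L(x,\phi_{0,v}\otimes\phi_{0,v}^\vee)}.
\]
By (F2) and (F4), the factor with $j=0$ is negative at $s=0$ and those with
$j>0$ are positive. By (F2) and the equality of $\gamma$-factors,
$Q_v(x)/Q_v(1-x)$ is positive for real $x$. So the factor at $v$ has the sign
$(-1)^{\ord Q_v}$.

By unitarity $\phi_v^\vee\simeq\overline{\phi_v}$, and likewise for
$\phi_{0,v}$. The functions $L(s,X\otimes\overline{X'})$ and
$L(s,X'\otimes\overline X)$ have the same order at $0$. Hence
$\ord Q_v\equiv o_1(\phi_v)-o_1(\phi_{0,v})\pmod2$. By
Lemma~\ref{lem:compare} this is even if $k$ is odd, and is congruent to
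$\sum_Vk\dim V/d_v=r_v$ if $k$ is even. Write the invariant of $\cA_v$ as
$x_v/N$. Then $r_v=\gcd(x_v,N)\equiv x_v\pmod2$, and $N$ divides $\sum x_v$.
So the product of the local signs is $1$.
\end{proof}

\begin{coro}\label{cor:residue}
Let $\pi$ be as in Theorem~\ref{thm:main}. Then
$\cZ(f)=-n\Res_{s=0}J(f,s)$ for $f\in\pi\times\pi$. If $P_\chi\neq0$, then
the pairing~\eqref{eq:pairing} is nonzero on $\pi\otimes\pi$, so
$\pi\simeq\pi^*$.
\end{coro}

\begin{proof}
Combine Propositions~\ref{prop:MS} and~\ref{prop:M0}.
\end{proof}

Theorem~\ref{thm:order} has not been used so far, so this corollary is
available in its proof.

\subsection{Normalized local periods}

\begin{prop}\label{prop:normalized}
Assume $\sigma_v\simeq\sigma_v^*$. Then
$J(\pi_v\nu^s)/\cL(s,\phi_{0,v})$ is holomorphic at $s=0$. Its value
$J_v^\natural$ there is nonzero if and only if conditions \textup{(2)} and
\textup{(3)} of Theorem~\ref{thm:main} hold at $v$.
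\end{prop}

\begin{proof}
We drop $v$. For a self-dual parameter $X$ we have
\[
\ord\cL(s,X)=o_2(X)+o_3(X)-\ord\gamma(s,\Sym^2X\otimes\mu,\psi).
\]
The last term is the same for $\phi$ and $\phi_0$. By
Theorem~\ref{thm:order}, the order in question is the sum, over the bounded
summands $V$ of the parameter of $\sigma$, of
\[
\partial=\partial_2+\partial_3-\beta(V[k]').
\]
We show that $\partial\leq0$, with equality exactly when $V$ violates neither
(2) nor (3).

Suppose $d\mid\dim V$. Then $\partial=-\beta(V)$ for odd $k$, and
$\partial=0$ for even $k$. This agrees with (2), and $V$ cannot violate (3).

Suppose $d\nmid\dim V$. Then
$\partial=-t\iota'-\kappa(V)\iota-\beta(V[k]')$, and only centered terms
contribute to $\beta$. Condition (3) fails exactly when $E$ splits and
$t\iota'>0$. If $t>0$, then $\rho$ is not symplectic. If $t>0$ and $E$ is a
field, then $t=1$ and $\rho$ is orthogonal. If $E$ splits and $\rho$ is
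self-dual, then $t$ is $0$ or $2$. For self-dual $\rho$ and $j\geq1$ we have
\[
\epsilon(\rho\otimes S_j)=\epsilon(\rho)^j(-1)^{(j-1)t}.
\]
This follows from the definition of the root number of a Weil--Deligne
representation, and over $\R$ from the root numbers of characters of
$\C^\times$. There are three cases.

\emph{Case 1: $k/h$ is even.} Then $\iota=\iota'=0$ and there is no centered
term, so $\partial=0$. Both $k$ and $k\dim V/d$ are even, so (2) and (3)
hold.

\emph{Case 2: $k$ is odd.} Then $\iota=0$ and there is one centered term
$\rho\otimes S_j$, with $j\equiv l\pmod2$. If $j>0$, then $\iota'=0$. The
term is symplectic exactly when $V$ is, and it then has the same sign
$\epsilon$. Its dimension divided by $d$ is congruent to $k\dim V/d$ modulo
$2$. So $\partial$ is $0$ or $-1$ according as (2) holds or fails. If $j=0$,
then $l$ is even, $\iota'=1$ and $\partial=-t$. When $E$ is a field, $t>0$
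means that $V$ is symplectic with $\epsilon(V)=-1$, which is the failure of
(2). When $E$ splits, (2) holds, and $t>0$ is the failure of (3).

\emph{Case 3: $k$ is even and $k/h$ is odd.} Then $h$ is even and $r_0$ is
odd. If $l$ is even we conclude as in Case 1. Let $l$ be odd. Then $\iota=1$
and $\kappa(V)=\kappa(\rho)$, and (2) fails exactly when $V$ is symplectic.
The centered terms are $\rho\otimes S_{(a+1)h}$ and $\rho\otimes S_{ah}$. If
$V$ is symplectic, they are not, and $t=0$; so $\partial=-1$. If $V$ is not
self-dual, then $\partial=-t\iota'$, which is negative exactly when (3)
fails. If $V$ is orthogonal, the nonzero centered terms are symplectic with
sign $(-1)^t$, and their dimensions divided by $d$ are $(a+1)r_0$ and $ar_0$.
For $a>0$ exactly one of them contributes to $\beta$, so $\partial=0$. For
$a=0$ we find $\partial=0,0,-2$ for $t=0,1,2$, and (3) fails exactly when
$t=2$.
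\end{proof}

\section{Proofs of the main theorems}

In this section we take Proposition~\ref{prop:basic} and
Theorem~\ref{thm:order} for granted.

\subsection{Proof of Theorem~\ref{thm:main}}
Put $\cL(s,\pi_0)=\prod_v\cL(s,\phi_{0,v})$. After cancellation,
\[
\cL(s,\pi_0)=\prod_{e\in C_k}L(s+\half+e,\sigma_E\otimes\chi)
\prod_{j=0}^{k-1}\frac{L(2s-j,\sigma,\wedge^2\otimes\mu)}
{L(2s+j+1,\sigma,\Sym^2\otimes\mu)}.
\]
We apply (F4). The second product has order $1$ if the exterior square has a
pole at $1$, order $-1$ if the symmetric square does, and order $0$
otherwise. For odd $k$, the order of the first product is minus the order of
vanishing of $L(s,\sigma_E\otimes\chi)$ at $\frac12$. For even $k$ it is $0$,
except in case (c), where it is $2$ and the second product has order $-1$.
Hence $\ord\cL(s,\pi_0)\leq1$, with equality exactly when condition (1)
holds.

Suppose that~\eqref{eq:pairing} is nonzero on $\pi\otimes\pi_2$ and that
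$\sigma\simeq\sigma^*$. By~\eqref{eq:euler} and
Propositions~\ref{prop:basic} and~\ref{prop:normalized},
\begin{equation}\label{eq:res}
\Res_{s=0}J(f,s)=\Res_{s=0}\cL(s,\pi_0)\prod_vJ_v^\natural(f_v),
\end{equation}
where almost all factors are $1$. This linear form is nonzero if and only if
(1), (2) and (3) hold.

If $P_\chi\neq0$, then Corollary~\ref{cor:residue} shows that
$\sigma\simeq\sigma^*$, that~\eqref{eq:res} applies with $\pi_2=\pi$, and
that it is nonzero. So the three conditions hold. Conversely assume them.
Then $\sigma\simeq\sigma^*$ by (1). Take for $\pi_2$ the space of the
functions $\overline\varphi\mu^{-1}$ with $\varphi\in\pi$. Then~\eqref{eq:res}
is nonzero. By Proposition~\ref{prop:MS}, $\cZ$ is nonzero on
$\pi\times\pi_2$ or on $\pi_2\times\pi$. In both cases $P_\chi\neq0$ on
$\pi$. \qed

\medskip
Corollary~\ref{cor:residue} and~\eqref{eq:res} also give the following
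formula for $P_\chi\otimes P_\chi$.

\begin{theorem}\label{thm:formula}
Let $\pi$ be as in Theorem~\ref{thm:main}, and suppose that the
pairing~\eqref{eq:pairing} is nonzero on $\pi\otimes\pi$. Then for every pure
tensor $f\in\pi\times\pi$,
\[
\int_{P_\cB(\bA)\bs\GL_2(\cB)(\bA)}(P_\chi\otimes P_\chi)(f[h\xi])\chi(h)\rd h
=-n\Res_{s=0}\cL(s,\pi_0)\prod_vJ_v^\natural(f_v).
\]
\end{theorem}

\begin{proof}[Proof of Corollary~\ref{cor:direct}]
Here $k=1$, so the assertions on $L$-functions are condition (1a), and
$\phi_v$ is the parameter of $\sigma_v$. As in~\cite[Section~4.1]{XZ}, the
pole implies that $\phi_v$ lands in $\GSp_{2n}(\C)$ with similitude
$\mu_v^{-1}$. This known implication comes from descent to
$\mathrm{GSpin}_{2n+1}$ over number fields~\cite{AS,HS}, and from~\cite{Laf}
over function fields. So the summands of $\phi_v$ which are not symplectic
form pairs $V\oplus V^*$. By (F3) and condition (2) we get
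$\epsilon(\phi_v)=(-1)^{2n/d_v}=(-1)^{r_v}$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:converse}}
The representation $\pi_0$ comes from $\cA^\times$ if and only if $d_v$
divides the dimension of each irreducible summand of each local parameter,
and then $\pi$ is cuspidal~\cite{Bad,BR}. Let $2^{a_v}$ be the $2$-part of
$d_v$. If $P_\chi\neq0$, then $a_v\in I_v$ by Theorem~\ref{thm:main}. The
$2$-primary parts of the invariants of $\cA$ have orders $2^{a_v}$ and sum
zero. So the maximum of the $a_v$ is zero or is attained an even number of
times.

Conversely, such a family is realized by invariants of orders $2^{a_v}$ with
sum zero: choose them freely except at one place where $a_v$ is maximal, and
solve for the last one. Let $\cA$ be the resulting algebra of degree $2n$,
and $\pi$ the representation with transfer $\pi_0$. Then~\eqref{eq:res} is
nonzero, and its proof did not use an embedding of $E$. By
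Proposition~\ref{prop:MS}, $E$ embeds in $\cA$ and $P_\chi\neq0$.

It remains to construct the examples. Let $\chi=1$. Choose a cyclic extension
$K/F$ of degree $n$, linearly disjoint from $E$, in which the archimedean
places split completely. Choose finite places $v,v'$ of $F$ which are inert
in $E$ and split completely in $K$. Let $S$ be a nonempty set of places of
$K$ above $v$ or $v'$, of even cardinality, and let $Q/K$ be the quaternion
algebra ramified at $S$. It contains $KE$. For $w\in S$, infinitely many
irreducible representations of $Q_w^\times$ have a nonzero vector fixed by
$(KE)_w^\times$. Pick pairwise distinct ones of dimension greater than one.
By~\cite[Theorem~4.1]{PSP} they are the components of an automorphic
representation with nonzero $(KE)^\times$-period which is unramified at the
other finite places. Let $\sigma_1$ be its transfer to $\GL_2(\bA_K)$. It is
cuspidal. By Theorem~\ref{thm:main} for $n=1$, we have
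$L(\frac12,\sigma_{1,KE})\neq0$, and a discrete series component of
$\sigma_1$ has $\epsilon=-1$ exactly when its place lies in $S$.

No nontrivial element of $\mathrm{Gal}(K/F)$ fixes $\sigma_1$, so its
automorphic induction $\pi_0$ is cuspidal~\cite{AC}. It has trivial central
character, and $L(\frac12,\pi_{0,E})=L(\frac12,\sigma_{1,KE})\neq0$. Its
exterior square $L$-function is $\zeta_K(s)$ times Rankin--Selberg and Asai
$L$-functions, which do not vanish at $s=1$. So it has a pole there.

If $S$ consists of one place above $v$ and one above $v'$, then the parameter
of $\pi_{0,v}$ contains a character and a two-dimensional symplectic summand
with $\epsilon=-1$. Hence $I_v=\emptyset$. If $n$ is even, let $S$ instead be
the set of all places above $v$. Then $I_v=\{1\}$. At any other place the
summands are characters, or are two-dimensional and symplectic with
$\epsilon=1$, so the set there is $\{0\}$. The only family attains its
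maximum once. \qed

\section{Analysis of the orbits}\label{sec:orbits}

\subsection{Orbits}
We identify $P\bs G'$ with the set of $D$-subspaces $W\subset D^r\otimes E$
of dimension $r$. Let $W_0$ be the largest $E$-stable subspace of $W$, and
put $j=\dim W_0$. When $E$ is split, an embedding $E\to\cA$ always means one
which makes $\cA$ a free $E$-module.

\begin{lemma}\label{lem:orbits}
The $H'$-orbit of $W$ is determined by the $D\otimes E$-module $W_0$. For
$j=0$ it is the open orbit $G\bs H'$. For $0<j<r$, the unipotent radical of
the stabilizer maps onto a product of unipotent radicals of proper parabolic
subgroups in $\GL(D^{2r}/W)\times\GL(W)$. For $j=r$ the orbit is closed.
There is a closed orbit with $W$ free over $E$ exactly when $E$ embeds in
$\cA$. It is then unique, and its stabilizer is conjugate to $P_\cB$.
\end{lemma}

We call this last orbit \emph{balanced}.

\begin{proof}
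Write $W=W_0\oplus W_1$. Since $W_0=\{x\in W\mid x\tau\in W\}$, the sum
$W_0+W_1+W_1\tau$ is direct. As $D\otimes E$ is semisimple,
\[
D^r\otimes E=W_2\oplus(W_1\otimes E)\oplus W_0
\]
with $W_2$ an $E$-stable subspace of dimension $j$, whose isomorphism class
is determined by that of $W_0$. This classifies the orbits. The stabilizer
is the product of $\GL_E(W_2)\times\GL(W_1)\times\GL_E(W_0)$ and the
unipotent radical of the parabolic subgroup of $H'$ fixing
$W_0\subset W+W\tau$. That radical maps onto
$\Hom_D(W_2,W_1\tau)\times\Hom_D(W_1,W_0)$. The last assertions follow from
the Skolem--Noether theorem.
\end{proof}

\subsection{Multiplicativity and convergence}
From now on $F$ is local. Let $r=r_1+r_2$, and let $G_i,G_i',H_i'$ be the
groups attached to $r_i$. Let $Q\subset G$ be the parabolic subgroup of type
$(r_1,r_2)$, with unipotent radical $U$, and let $Q_E,U_E\subset H'$ be their
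groups of $E$-points. Let $w$ be the permutation matrix which exchanges the
middle blocks of $(r_1,r_2,r_1,r_2)$. For representations $Y_i$ of $G_i'$ and
$\ell_i\in\Hom_{H_i'}(Y_i,\chi^{-1})$, put
\[
(\ell_1\times\ell_2)(f)=\int_{Q_E\bs H'}(\ell_1\otimes\ell_2)(f(wh))\chi(h)
\rd h,\quad f\in Y_1\times Y_2.
\]
This is an integral over a compact orbit. It is nonzero if both $\ell_i$ are,
and it preserves holomorphy in parameters.

\begin{lemma}\label{lem:mult}
\textup{(i)} In the range of absolute convergence,
\[
J(\pi_1\times\pi_2)\doteq(J(\pi_1)\times J(\pi_2))\circ M(\pi_2,\pi_1^*).
\]
\textup{(ii)} Let $0\neq\ell\in\Hom_{H_2'}(Y,\chi^{-1})$, and let
$Y'\subset\pi_1^*$ be a nonzero subrepresentation. If $J(\pi_1)$ and
$M(Y,\pi_1^*)$ converge absolutely, then
$(J(\pi_1)\times\ell)\circ M(Y,\pi_1^*)$ is nonzero on
$\pi_1\times Y\times Y'$.
\end{lemma}

\begin{proof}
(i) View $f$ in $\pi_1\times\pi_2\times\pi_1^*\times\pi_2^*$. The pairing on
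$\pi_1\times\pi_2$ is an integral over $Q\bs G$. So the left side is an
integral over $Q\bs H'$. Perform it successively over $U\bs U_E$, over
$G_1\bs H_1'\times G_2\bs H_2'$, and over $Q_E\bs H'$. The element
$1+y\tau\in U_E$ is an upper triangular unipotent matrix times the elementary
matrix with $y$ in the block $(3,2)$. Hence the first integration is
$M(\pi_2,\pi_1^*)$, and the others give $J(\pi_1)\times J(\pi_2)$.

(ii) Restriction identifies
$U_E=\Hom_{D\otimes E}(D^{r_1}\otimes E,D^{r_2}\otimes E)$ with
$\Hom_D(D^{r_1},D^{2r_2})$, the domain of the integral $M(Y,\pi_1^*)$. So the
linear form is
\[
f\mapsto\int_{(G_1\times H_2')\bs H'}
(\langle\cdot\rangle\otimes\ell)(f(w'h))\chi(h)\rd h,
\]
where the permutation matrix $w'$ represents the flag
$D^{r_1}\subset D^{r_1}\oplus(D^{r_2}\otimes E)$. The stabilizer of this flag
in $H'$ is $G_1\times H_2'$, and its orbit is open by a count of dimensions.
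The form $\langle\cdot\rangle\otimes\ell$ is nonzero on
$\pi_1\otimes Y\otimes Y'$. So a suitable section with small support in this
orbit has nonzero integral.
\end{proof}

If $\pi=\Pi_1/\Pi_0$ is a subquotient of $\Pi$, then
$\pi^*=\Pi_0^\perp/\Pi_1^\perp$, and $J(\pi)$ is induced by the restriction
of $J(\Pi)$ to $\Pi_1\times\Pi_0^\perp$. So convergence, continuation and
functional equations pass to subquotients.

The elements $x+\tau$ with $x\in\cA$ and $q(x)$ invertible represent a dense
open subset of $G\bs H'$. Since
$x+\tau=\left(\begin{smallmatrix}-q(x)&x+q_1\\0&1\end{smallmatrix}\right)w(x)$,
we have
\begin{equation}\label{eq:cell}
J(\pi\nu^s)(f)\doteq\int_\cA\bigl\langle(\pi(-q(x))\otimes1)f(w(x))
\bigr\rangle\chi(x+\tau)\nu(q(x))^{s-N/2}\rd x.
\end{equation}
The $H'$-translates of the big cell cover $P\bs G'$. By a partition of unity,
in estimates we may assume that $f(w(x))$ has compact support in $x$. The
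zero set of $q$ is the trace of the closed orbits on the big cell. It is a
smooth union of conjugacy classes of codimension at least $N^2/2$, with
equality only for the balanced orbit. Locally $\|q(x)\|$ is comparable to the
distance from $x$ to this set.

\begin{lemma}\label{lem:conv}
If $\pi$ is a product of twists of discrete series with positive exponents,
then $J(\pi)$ converges absolutely.
\end{lemma}

\begin{proof}
Bound the matrix coefficients of the discrete series by Harish-Chandra's
function $\Xi$. This reduces us to $\chi=1$, to
$\pi=\nu^{s_1}\times\dots\times\nu^{s_r}$ with all $s_i>0$, and to the
spherical section. The integrand is then positive, so
Lemma~\ref{lem:mult}(i) applies by Tonelli's theorem. The intertwining
integrals converge because $s_i+s_j>0$. For $r=1$ we have
$\nu(q(x))\asymp\|q(x)\|^N$, so~\eqref{eq:cell} converges for $s>0$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:basic}]
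Convergence follows from Lemma~\ref{lem:conv}. Let $N=1$, so that $\pi=\xi$
is a character. For a Schwartz function $\Phi$ on $E=F^2$ put
\[
f_\Phi(g)=\xi(g)\nu(g)^{1/2}\int_{F^\times}\Phi((0,y)g)(\xi^2\mu)(y)\abs y
\rd^\times y.
\]
Then $J(\xi)(f_\Phi)$ is the Tate integral
\begin{equation}\label{eq:tate}
J(\xi)(f_\Phi)=\int_{E^\times}\Phi(h)(\xi_E\chi)(h)\abs h_E^{1/2}\rd^\times h.
\end{equation}
This proves the proposition for $N=1$. The general unramified formula follows
from Lemma~\ref{lem:mult}(i) and the Gindikin--Karpelevich formula. For
$\cA=\bH$, the integral~\eqref{eq:cell} is meromorphic in $s$ and $\chi$ by
the continuation of complex powers of polynomials. Multiplicativity and
passage to subquotients now settle the archimedean case.

Let $F$ be nonarchimedean. Filter $\pi\nu^s\times\pi^*\nu^{-s}$ by the
orbits. By Frobenius reciprocity and Lemma~\ref{lem:orbits}, an
$(H',\chi^{-1})$-equivariant form on the graded piece of $W$ factors through
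the Jacquet module of $\pi$ of type $(j,r-j)$. Let $z\in F^\times$ act as a
scalar on $W_2$ and trivially on the other two summands. Comparing modulus
characters, such a form can be nonzero only if
\begin{equation}\label{eq:exponent}
\theta(z)\chi(z)\abs z^{g+djs}=1\ \text{ for all }z,\qquad
g=\half d^2j^2-\dim_F\Hom_{D\otimes E}(W_2,W_0).
\end{equation}
Here $\theta$ is one of the finitely many characters through which the center
of the first block acts on the normalized Jacquet module, and $\chi(z)$ is
the value of $\chi$ on $z\in H'$. We have $g\geq0$, with equality exactly
when $W_0$ is free over $E$. For generic $s$, \eqref{eq:exponent} excludes
all orbits with $j>0$, and the space of equivariant forms has dimension at
most one. By Bernstein's continuation principle, $J(\pi\nu^s)$ is a rational
function of $\nu^s$ and of the unramified twists of $\chi$.
\end{proof}

\subsection{Discrete series}
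A representation is called \emph{$\chi$-distinguished} if $E$ embeds in $\cA$
and it has a nonzero $(H,\chi^{-1})$-equivariant linear form. For $F$
nonarchimedean, $\St_l(\rho)$ is the discrete series attached to the segment
of length $l$ centered at a unitary cuspidal $\rho$.

\begin{lemma}\label{lem:simple}
Let $\delta$ be a discrete series. Then $\ord J(\delta\nu^s)\leq1$. Suppose
that equality holds.
\begin{enumerate}
\item The representation $\delta$ is $\chi$-distinguished. In particular $r$
is even if $E$ is split.
\item If $F$ is archimedean, then $\phi_\delta$ is symplectic.
\item If $F$ is nonarchimedean, $\delta=\St_l(\rho)$ and $\mu$ has finite
order, then $\rho$ is self-dual, or $\rho$ is $\chi'$-distinguished for some
$\chi'$ of finite order extending $\mu$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $F$ be archimedean. For $N=1$ there is no pole, by~\eqref{eq:tate}. For
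$N=2$ the matrix coefficients of $\delta$ are $O(\nu(g)\|g\|^{-2})$, with a
bound that is continuous in the smooth vectors~\cite{Sun}. So for $s>0$ the
integrand of~\eqref{eq:cell} is bounded by a seminorm of $f(w(x))$ times
$\|q(x)\|^{2s-2}$. Hence $sJ(\delta\nu^s)(f)$ is bounded as $s\to0^+$, and
tends to zero if $f$ vanishes on the balanced orbit. A nonzero residue is
therefore an equivariant form on the sections over that orbit. Frobenius
reciprocity gives (1). Then $\omega_\delta\mu=1$, which is (2).

Let $F$ be nonarchimedean, and consider sections with coefficients in
$\C[[s]]$. The polar part of $J(\delta\nu^s)$ is an equivariant
$\C[[s]]$-linear map to $\C((s))/\C[[s]]$ which kills the sections supported
in the open orbit. By Casselman's criterion,
$\abs{\theta(z)}=\abs z^x$ with $x>0$ if $0<j<r$. So on every orbit with
$j>0$ other than the balanced one, the two sides of~\eqref{eq:exponent}
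differ by a unit of $\C[[s]]$ when $z$ is a uniformizer. Thus the polar part
factors through restriction to the balanced orbit. There it is killed by
$(\omega_\delta\mu^{N/2})(z)\abs z^{Ns}-1$, which has at most a simple zero.
This proves the bound and (1).

For (3), suppose that $\rho$ is not self-dual. The representation $\delta$ is
a subquotient of a product of twists $\rho\nu^{x_i}$ with $x_i$ real. The
intertwining operators in Lemma~\ref{lem:mult}(i) are holomorphic at real
points. So $J(\rho\nu^s)$ has a pole at some $x_i$, and by cuspidality its
leading term lives on the closed orbits. If $E$ is a field, the closed orbit
is balanced. Then $x_i=0$ by~\eqref{eq:exponent}, $\rho$ is
$\chi$-distinguished, and $\chi$ has finite order.

If $E$ is split, we first replace $\chi$ by
$\chi_y=(\chi_1\nu^y,\chi_2\nu^{-y})$. The leading term along a polar divisor
in $(s,y)$ vanishes on the open orbit. So by~\eqref{eq:exponent}, the only
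possible polar divisor of $J(\delta\nu^s)$ through $(0,0)$ is $s=0$. Hence
the pole persists for all $y$ outside a discrete set. On an unbalanced closed
orbit $\chi_y(z)$ depends on $y$, so~\eqref{eq:exponent} fails there for all
the $\rho\nu^{x_i}$, again for $y$ outside a discrete set. The $y$ for which
$\chi_y$ has finite order are dense in $i\R$. For one of them the argument of
the previous paragraph applies.
\end{proof}

\section{The functional equation}

Fix a nontrivial character $\psi$ of $F$ and put $\psi_E(a\tau+b)=\psi(a)$.
Define
\[
\Gamma(s,\phi)=\gamma(s+\half,\phi_E\otimes\chi,\psi_E)
\frac{\gamma(2s+1,\wedge^2\phi\otimes\mu,\psi)}
{\gamma(2s,\Sym^2\phi\otimes\mu,\psi)}.
\]
Up to the corresponding $\epsilon$-factors, we have
\begin{equation}\label{eq:GammaL}
\Gamma(s,\phi)\frac{\cL(s,\phi)}{\cL(-s,\phi^*)}=
\frac{L(2s,\phi\otimes\phi\otimes\mu)}{L(2s+1,\phi\otimes\phi\otimes\mu)}.
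\end{equation}

\begin{theorem}\label{thm:FE}
For each irreducible $\pi$ there is a constant $u(\pi)$ of absolute value one
such that
\[
J(\pi^*\nu^{-s})\circ M(\pi\nu^s,\pi^*\nu^{-s})\doteq
u(\pi)\,\omega_\pi(-1)\,\Gamma(s,\phi_\pi)\,J(\pi\nu^s).
\]
It does not depend on $E$, $\tau$, $\chi$ or $\psi$. We have $u(\pi)=1$ if
$D=F$, and $u(\St_l(\rho))=u(\rho)^l$. If $\Pi$ is a unitary cuspidal
automorphic representation which has a Jacquet--Langlands transfer, then
$\prod_vu(\Pi_v)=1$.
\end{theorem}

\begin{proof}
\emph{Step 1: $N=1$.} Put
$\widehat\Phi(y)=\int_E\Phi(x)\psi_E(x\bar y)\rd x$. Tate's functional
equation over $F$ gives
$Mf_\Phi\doteq\xi(-1)\gamma(0,\xi^2\mu,\psi)^{-1}f^*_{\widehat\Phi}$, where
$f^*$ is formed with $\xi^*$. We have
$(\xi^*_E\chi)(\bar y)=(\xi_E\chi)^{-1}(y)$. So~\eqref{eq:tate} and Tate's
functional equation over $E$ give the identity with $u=1$.

\emph{Step 2: multiplicativity.} For $\pi=\pi_1\times\pi_2$ we have
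\[
M(\pi,\pi^*)=M(\pi_1,\pi_2^*)\circ
\bigl(M(\pi_1,\pi_1^*)\times M(\pi_2,\pi_2^*)\bigr)\circ M(\pi_2,\pi_1^*).
\]
Apply Lemma~\ref{lem:mult}(i) to $\pi$ and $\pi^*$. If $\pi_1$ and $\pi_2$
satisfy a functional equation, so does $\pi$, and its factor is the product
of their factors and of $M(\pi_2^*,\pi_1)M(\pi_1,\pi_2^*)$.
By~\eqref{eq:plancherel} the latter is
$\doteq\gamma(1,V,\psi)/\gamma(0,V,\psi)$ with
$V=\phi_1\otimes\phi_2\otimes\mu$. This is exactly the cross term in
$\Gamma(0,\phi_1\oplus\phi_2)$. Now pass to subquotients, using the
invariance of $\gamma$-factors recalled in Subsection~\ref{ss:speh}. We see
that the identity for cuspidal representations (for $r=1$, if $F$ is
archimedean) implies it in general, with $u$ multiplicative. In particular it
holds with $u=1$ for subquotients of principal series of $\GL_N(F)$.

Replacing $\tau$ by $a\tau+b$ conjugates $H'$ by
$\left(\begin{smallmatrix}a&b\\0&1\end{smallmatrix}\right)$. This, or a
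change of $\psi$, multiplies the ratio of the two sides by a factor depending
only on $N$, $\omega_\pi$, $\mu$ and $s$. The case of principal series shows
that this factor is $\doteq1$.

\emph{Step 3: cuspidal representations.} Let $F$ be nonarchimedean and $\pi$
cuspidal. After a twist, $\omega_\pi$ has finite order. By generic
uniqueness, the identity holds with a nonzero rational function
$u(s;E,\chi)$ in place of $u(\pi)$. We treat $r=1$ before $r>1$.

Choose a global field with $d$ places $v_1,\dots,v_d$ whose completions are
$F$. Choose a central simple algebra which is $M_r(D)$ at these places. If
$d>1$ and $r>1$, let it have invariants $\pm1/N$ at two further finite
places. Let it be split elsewhere. It is split or a division algebra, so the
global transfer is available. By the Grunwald--Wang theorem there is a Hecke
character of finite order which equals $\omega_\pi$ at each $v_i$. There is a
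cuspidal $\Pi$ with this central character, such that $\Pi_{v_i}=\pi$ and
$\Pi_v$ is a subquotient of a principal series at every other split place of
the algebra. For function fields this is~\cite[Theorem~1.1]{GL}. For number
fields it is the Poincar\'e series construction of~\cite[Appendice~1]{Hen}:
take matrix coefficients at the $v_i$, principal series types at the other
finite split places, and a small support at infinity.

Take any pairs $(E_i,\chi_i)$, $1\leq i\leq d$, with $\chi_i$ of finite
order. They are the localizations at the $v_i$ of a quadratic field extension
and a Hecke character of finite order. Compare the functional equation of
Proposition~\ref{prop:MS} with those of (F4), using~\eqref{eq:euler},
\eqref{eq:GammaL} and the unramified formula. We find that the product of all
the local factors $u$ is $\doteq1$. By Step 2 and the case $r=1$,
\[
\prod_{i=1}^du(s;E_i,\chi_i)\doteq u_0,
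\]
where $u_0$ is a constant independent of the $(E_i,\chi_i)$, and $u_0=1$ if
$d=1$. Taking all pairs equal shows that $u(s;E,\chi)$ is constant in $s$.
Varying one pair shows that it is independent of $(E,\chi)$, up to $\doteq$.
Characters of finite order are dense, so this extends to all unitary $\chi$.

\emph{Step 4: $\cA=\bH$.} We may assume that $\pi$ is trivial on $\R_{>0}$.
Take the quaternion algebra over $\mathbb Q$ ramified at $\infty$ and a prime
$p$. With a deep enough level at $p$, there is an automorphic $\Pi$ with
$\Pi_\infty=\pi$ which is unramified outside $p$. The same comparison gives
the identity, with $u(\pi)=u(\Pi_p)^{-1}$, whenever $\chi$ is the archimedean
component of a Hecke character of a quadratic field. Such $\chi$ are dense,
and both sides are meromorphic in $(s,\chi)$.

The identity is now known at all places, and the same comparison gives the
product formula.
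\end{proof}

\section{The order of the pole}\label{sec:order}

\subsection{Signs}
An irreducible self-dual $\pi$ carries a nonzero bilinear form
$\pi\otimes\pi\to\mu^{-1}$, unique up to a scalar. Put $c(\pi)=1$ if it is
symmetric and $c(\pi)=-1$ if it is alternating. Put
\[
c'(\pi)=c(\pi)\mu(-1)^{\lfloor N/2\rfloor},\qquad\Delta(\pi)=u(\pi)c'(\pi).
\]
The number $\Delta(\pi)$ depends on $(E,\chi)$ only through $\mu$. For
$\mu=1$ the sign $c$ is the subject of~\cite{Pra,PR}, from which we borrow
the use of Whittaker models and of a product formula.

\begin{lemma}\label{lem:signs}
\begin{enumerate}
\item If $D=F$, then $\Delta(\pi)=1$.
\item If $\rho$ is self-dual, then $\Delta(\St_l(\rho))=\Delta(\rho)^l$.
\item Let $\Pi$ be a cuspidal automorphic representation which has a
transfer. If~\eqref{eq:pairing} is nonzero on $\Pi\otimes\Pi$, then
$\prod_v\Delta(\Pi_v)=1$.
\item Let $\delta$ be a self-dual discrete series. Put $m_0=1$ if
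$\phi_\delta$ is symplectic and $m_0=0$ otherwise. Then
$(-1)^{\ord J(\delta\nu^s)-m_0}=\Delta(\delta)\epsilon(\phi_\delta)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Consider
$Y=\pi_1\times\dots\times\pi_j\times\pi'\times\pi_j^*\times\dots\times\pi_1^*$,
where $\pi'$ is irreducible and self-dual, of degree $N'\geq0$. Let $L$ be
the Levi subgroup and $w$ the permutation matrix reversing the blocks. After
twisting the $\pi_i$, the intertwining operator attached to $w$ gives a
bilinear form
\[
(f,f')\mapsto\int_{L\bs G}B_L(f(wg),f'(g))\mu(g)\rd g,
\]
where $B_L$ pairs opposite factors. The substitution $g\mapsto wg$ shows that
its sign is $c(\pi')\mu(-1)^{(N-N')/2}$. A leading term in the twist gives a
nonzero form of that sign on $Y$. Suppose that $Y$ has a unique irreducible
quotient $\pi$, which is self-dual and occurs in $Y$ with multiplicity one.
Then every map $Y\to Y^*$ factors through $\pi$, so $c'(\pi)=c'(\pi')$. This
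proves (2), and it reduces (1) to tempered $\pi$.

For tempered $\pi$ and $D=F$, put $y=\mathrm{diag}(\dots,1,-1,1)$. By
uniqueness of Whittaker models,
$(AW)(g)=\overline{W(yg)}\mu(g)^{-1}$ defines an antiunitary operator on the
Whittaker model of $\pi$, with $A^2=\mu(\det y)$. The form $(W,AW')$ has the
sign $\mu(\det y)=\mu(-1)^{\lfloor N/2\rfloor}$. This proves (1). Part (3)
holds because~\eqref{eq:pairing} is symmetric.

For (4), identify $\delta^*$ with $\delta$. Then $J(\delta^*\nu^{-s})$
becomes $c(\delta)J(\delta\nu^{-s})$. Put $\phi=\phi_\delta$ and
$X=\wedge^2\phi\otimes\mu\simeq X^\vee$. We have
\[
\Gamma(s,\phi)=
\frac{\gamma(s+\frac12,\phi_E\otimes\chi,\psi_E)}
{\gamma(2s,\phi\otimes\phi^\vee,\psi)}\cdot\det X(-1)\cdot
\frac{\gamma(2s,X,\psi)}{\gamma(-2s,X,\psi)}.
\]
Let $s\to0^+$. The first numerator tends to $\epsilon(\phi)$. The first
denominator has the sign $\omega_\delta(-1)^{N-1}$, by (F2). We have
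$\det X(-1)=\omega_\delta(-1)^{N-1}\mu(-1)^{\lfloor N/2\rfloor}$, and the
last quotient tends to $(-1)^{m_0}$. Now compare the signs of the leading
terms in Theorem~\ref{thm:FE}, using Lemma~\ref{lem:localM}.
\end{proof}

\subsection{The case of discrete series}

\begin{prop}\label{prop:discrete}
Let $\delta$ be a discrete series of $\GL_r(D)$. Then $J(\delta\nu^s)$ has a
pole at $s=0$ if and only if $\phi_\delta$ is symplectic and
$\epsilon(\phi_\delta)=(-1)^r$. Equivalently, Theorem~\ref{thm:order} holds
for $\delta$.
\end{prop}

\begin{proof}
\emph{Step 1: a reformulation.} The order is $0$ or $1$ by
Lemma~\ref{lem:simple}. By Lemma~\ref{lem:signs}(4) and (F3), for self-dual
$\delta$ the proposition is equivalent to
\begin{equation}\label{eq:Delta}
\Delta(\delta)=(-1)^r\ \text{ if $\phi_\delta$ is symplectic},\qquad
\Delta(\delta)=1\ \text{ if $\phi_\delta$ is orthogonal}.
\end{equation}
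This holds if $D=F$, by Lemma~\ref{lem:signs}(1). It also holds if $r$ is
odd. Indeed we may compute $\Delta$ with $E=F\times F$ and $\chi=(1,\mu)$,
and then there is no pole and $\epsilon=1$. Together with
Lemma~\ref{lem:simple}(2), this settles the archimedean case. Let $F$ be
nonarchimedean. Twisting $\delta$ and $\chi$ in opposite directions, we may
assume that $\mu$ has finite order.

\emph{Step 2: globalization.} We use~\cite[Theorem~4.1]{PSP}: given global
$(\cA,E,\chi)$ and distinguished cuspidal representations at a finite
nonempty set of finite places, there is a cuspidal automorphic representation
with these components and with $P_\chi\neq0$. As we ask nothing at the other
places, the proof works over every global field. One forms a Poincar\'e
series from matrix coefficients with nonzero integral against $\chi$, and
shrinks the support at one further place until only the trivial coset in the
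discrete set $G(F)/H(F)$ contributes to the period.

We claim that if a cuspidal $\rho$ of $\GL_r(D)$ is $\chi$-distinguished,
with $\chi$ of finite order, then $\rho$ is self-dual and
$\Delta(\rho)=(-1)^r$. Here $N$ is even. The invariant of $D$ is $x/N$ with
$x\equiv r\pmod2$. By the Chinese remainder theorem, $-x$ is a sum of $j$
units modulo $N$, with $j=2$ for even $r$ and $j=3$ for odd $r$. So there is
a global division algebra which is $M_r(D)$ at one place, is a division
algebra at $j$ further finite places, and is split elsewhere. Globalize
$(E,\chi)$ so that at these $j$ places the extension is inert and the
character is trivial. Globalize $\rho$, together with the trivial
representations at these places, to a $\Pi$ with nonzero period. By
Corollary~\ref{cor:residue}, $\rho$ is self-dual and
Lemma~\ref{lem:signs}(3) applies. Each of the $j$ trivial representations has
the symplectic parameter $S_N$, hence $\Delta=-1$ by Step 1. This proves the
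claim.

By the claim and Lemma~\ref{lem:simple}(3), there is no pole if $\delta$ is
not self-dual. It remains to prove~\eqref{eq:Delta}. For
$\delta=\St_l(\rho)$ it follows from the case of $\rho$ and
Lemma~\ref{lem:signs}(2). Indeed for odd $l$ the type of the parameter and
the parity of the rank are those of $\rho$, and for even $l$ the rank is
even. So let $\delta=\rho$ be cuspidal, with $r$ even. We must show that
$\Delta(\rho)=1$. Take $E=F\times F$ and $\chi=(1,\mu)$.

\emph{Step 3: orthogonal parameters.} If $\Delta(\rho)=-1$, there is a pole
by Lemma~\ref{lem:signs}(4). Then $\rho$ is distinguished by
Lemma~\ref{lem:simple}, which contradicts Step 2.

\emph{Step 4: symplectic parameters.} The parameter of $\rho$ is
$\phi_{\rho_0}\otimes S_h$, where $\rho_0$ is a cuspidal representation of
$\GL_{N/h}(F)$ and $h$ is prime to $r$. So $h$ is odd and $\phi_{\rho_0}$ is
symplectic. By Step 1, $J(\rho_0\nu^s)$ has a pole, so $\rho_0$ is
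distinguished. Globalize it to a cuspidal $\sigma$ with nonzero period whose
components at three places $v_1,v_2,v_3$ are $\rho_0$. Then
$\sigma\simeq\sigma^*$ by Corollary~\ref{cor:residue}. As in Step 2, there is
a global division algebra of degree $N$ which is $M_r(D)$ at $v_1$, is a
division algebra at $v_2$ and $v_3$, and is split elsewhere.
By~\cite{Bad,BRo}, $\Speh(\sigma,h)$ is the transfer of a representation
$\Pi$ of its unit group. By multiplicity one and strong multiplicity one,
\eqref{eq:pairing} is nonzero on $\Pi\otimes\Pi$. By
Subsection~\ref{ss:speh}, each $\Pi_{v_i}$ has parameter
$\phi_{\rho_0}\otimes S_h$. Hence $\Pi_{v_1}=\rho$, and
$\Delta(\Pi_{v_2})=\Delta(\Pi_{v_3})=-1$ by Step 1. The product formula gives
$\Delta(\rho)=1$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:order}}
Let $\delta_1\nu^{e_1}\times\dots\times\delta_t\nu^{e_t}$ be the standard
module of $\pi$. For $z\in\C^t$ put $a_i=\delta_i\nu^{e_i+z_i}$. Let $\Theta$
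be the product of the $a_i$ with $e_i=0$. For each other $i$, choose the one
of $a_i,a_i^*$ whose exponent at $z=0$ is positive. Let $\Sigma$ be the
product of these in nonincreasing order of exponents. A tilde will denote a
product taken in the reverse order. The exponents of
\[
\cS=\Sigma\times\Theta\times\Theta^*\times\widetilde\Sigma^*
\]
are nonincreasing at $z=0$.

Let $Y=b_1\times\dots\times b_t$ be a product, in any order, containing one
of $a_i,a_i^*$ for each $i$. Put
$J^\circ(Y)=J(Y)/\cL(0,\bigoplus\phi_{b_i})$, and let $\ell_Y$ be the
composite of $R:\cS\to Y\times Y^*$ with $J^\circ(Y)$. It is a meromorphic
function of $z$.

\emph{Step 1: $\ell_Y$ is independent of $Y$, up to a nowhere vanishing
holomorphic function of $z$.} The cross terms in $\cL$ are the normalizing
factors of the operators in Lemma~\ref{lem:mult}(i). Therefore
\begin{equation}\label{eq:Jcirc}
J^\circ(Y)\doteq(J^\circ(b_1)\times\dots\times J^\circ(b_t))\circ R.
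\end{equation}
By Theorem~\ref{thm:FE} and~\eqref{eq:GammaL},
$J^\circ(b_i^*)\circ R(b_i,b_i^*)$ equals $J^\circ(b_i)$ up to
$\epsilon$-factors and a constant. So we may replace $b_i$ by $b_i^*$. If
$Y'$ is a rearrangement of $Y$, the operators $R:Y\to Y'$ and
$R:Y'^*\to Y^*$ are adjoint up to a constant. So, up to a constant,
$J^\circ(Y')\circ(R\times1)=J^\circ(Y)\circ(1\times R)$ on $Y\times Y'^*$.
Hence we may also rearrange $Y$.

\emph{Step 2: the choice $Y=\Sigma\times\Theta$.} By
Lemma~\ref{lem:mult}(i),
\[
\ell_Y\doteq(J^\circ(\Sigma)\times J^\circ(\Theta))\circ
R(\Theta\times\Theta^*,\Sigma^*)\circ R(\widetilde\Sigma^*\to\Sigma^*).
\]
Near $z=0$, the integrals $J(\Sigma)$ and $M(\Theta\times\Theta^*,\Sigma^*)$
converge absolutely, and their normalizing factors are finite and nonzero.
The last operator is holomorphic, and at $z=0$ it has a nonzero image
$Y'\subset\Sigma^*$. In~\eqref{eq:Jcirc} for $\Theta$, the operator $R$ is
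invertible at $z=0$. So by Proposition~\ref{prop:discrete},
$J^\circ(\Theta)$ is holomorphic at $z=0$, and on the line $z=(s,\dots,s)$ it
vanishes to the exact order $\beta(\phi_\pi)$. Apply
Lemma~\ref{lem:mult}(ii) to its leading term. We conclude that $\ell_Y$ is
holomorphic at $z=0$ and that $\ord\ell_Y=-\beta(\phi_\pi)$ on this line.

\emph{Step 3: the choice $Y=a_1\times\dots\times a_t$.} The polar divisors of
$J^\circ(Y)$ are given by conditions on some $z_i$ or $z_i+z_j$, so none
contains the line $z=(s,\dots,s)$. On this line $Y$ is the standard module of
$\pi\nu^s$, and $\widetilde Y^*$ is that of $\pi^*\nu^{-s}$. Factor
$R:\cS\to Y\times Y^*$ through $Y\times\widetilde Y^*$. The image of
$\widetilde Y^*$ in $Y^*$ is $\pi^*\nu^{-s}$. Hence
\[
\ell_Y\doteq\cL(s,\phi_\pi)^{-1}J(\pi\nu^s)\circ p_s,
\]
with $p_s$ as in Lemma~\ref{lem:surj}. Since $p_s$ is holomorphic at $0$ and
$p_0$ is surjective, $\ord\ell_Y=\ord J(\pi\nu^s)-\ord\cL(s,\phi_\pi)$.
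Comparison with Step 2 proves the theorem. \qed

\end{document}
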